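# When does any semidefinite relaxation solve sparse PCA?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Semidefinite programming (SDP) is the standard convex approach to sparse principal component analysis. We study it in the single-spike model with $n$ samples, dimension $p$, signal strength $\beta$ and a flat $k$-sparse spike. Krauthgamer, Nadler and Vilenchik showed that one particular relaxation fails for $k\gg\sqrt n$ when the signal is weak and $p/n$ is large. We find the exact threshold, and show that stronger relaxations do not move it. Let $p/n\to c$ and $n^{1/2+\varepsilon}\le k\ll n/\log p$. If $\beta>c+2\sqrt c$, the basic relaxation has a unique rank-one solution, and its penalized form recovers the support up to the information limit. If $\beta<c+2\sqrt c$, no relaxation of size $\exp(p^{\varepsilon/25})$ has a consistent solution. If the relaxation retains the $\ell_1$ constraint, its solution is asymptotically orthogonal to the spike. This covers the sum-of-squares hierarchy up to degree a small power of $n$, and uses no complexity assumption. Thresholded PCA already succeeds for $\beta>\sqrt c$, so all these relaxations need strictly more signal than PCA. When $p$ is a larger power of $n$, the gap becomes polynomial.

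## 1. Introduction

Principal component analysis (PCA) estimates the direction of largest variance by the leading eigenvector of the sample covariance matrix $\hat\Sigma$. This estimate is inconsistent when the dimension $p$ is comparable to the sample size $n$ [21, 27]. Sparse PCA repairs it by maximizing $w^T\hat\Sigma w$ over unit vectors with $k$ nonzero entries. That problem is NP-hard, which leads to convex relaxations.

*SDP-based algorithms.* Write $\mathcal S^p_+$ for the cone of positive semidefinite (PSD) matrices, $\langle X,Y\rangle=\operatorname{tr}(X^TY)$ and $\|X\|_S=\sum_{i,j}|X_{ij}|$. The relaxation of d'Aspremont et al. [7] and its penalized form are

$$\max\{\langle\hat\Sigma,X\rangle:\ X\in\mathcal S_+^p,\ \operatorname{tr}X=1,\ \|X\|_S\le k\},\tag{1.1}$$

$$\max\{\langle\hat\Sigma,X\rangle-\tau\|X\|_S:\ X\in\mathcal S_+^p,\ \operatorname{tr}X=1\}.\tag{1.2}$$

One can tighten (1.1) by adding variables and constraints. The following definition allows every way of doing so. Let $\mathcal W_k$ be the set of vectors in $\mathbb R^p$ with exactly $k$ nonzero entries, each equal to $\pm1/\sqrt k$.

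**Definition 1.1.** A *relaxation of size $r$* is a set $\mathcal C=\pi(\mathcal L\cap\mathcal S_+^r)$, where $\mathcal L$ is an affine space of symmetric $r\times r$ matrices and $\pi$ is linear, such that

$$\{ww^T:w\in\mathcal W_k\}\subseteq\mathcal C\subseteq\{X\in\mathcal S_+^p:\operatorname{tr}X=1\}.$$

It is *$\ell_1$-bounded* if $\|X\|_S\le k$ on $\mathcal C$. Its value is $\operatorname{val}(\mathcal C)=\sup_{X\in\mathcal C}\langle\hat\Sigma,X\rangle$.

The set $\mathcal C$ may depend on $n,p,k$ and the signal strength, but not on the samples or the spike. It need not be symmetric or efficiently constructible. Program (1.1) has size $O(p^2)$. The sum-of-squares relaxation of degree $D$ has size $p^{O(D)}$, and intersecting it with (1.1) makes it $\ell_1$-bounded.

*Single-spike input model.* We observe

$$x_i=\sqrt\beta\,u_iz+\xi_i,\qquad i=1,\dots,n,\tag{1.3}$$

where $z\in\mathcal W_k$, and the $u_i\sim N(0,1)$ and $\xi_i\sim N(0,I_p)$ are independent. Let $\Xi$ be the $n\times p$ matrix with rows $\xi_i$. The data matrix is $\mathcal X=\sqrt\beta\,uz^T+\Xi$, and $\hat\Sigma=\mathcal X^T\mathcal X/n$. The *overlap* of a trace-one PSD matrix $X$ is $z^TXz\in[0,1]$. It tends to one exactly when $\|X-zz^T\|\to0$, and we then call $X$ *consistent*.

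*Information versus computational limits.* Suppose $\beta$ is fixed and $p/n\to c$. The support of $z$ can be identified for $k$ up to order $n/\log p$ [1]. For $\beta<\sqrt c$, known efficient methods stop at order $\sqrt n$ [10]. Amini and Wainwright [1] proved that (1.2) reaches the information limit whenever it has a rank-one solution, and left open when this happens.

Krauthgamer, Nadler and Vilenchik [23] gave a negative answer in part of the parameter range. For $k\ge2p/\sqrt n$ and $\beta\le\sqrt{p/n}$, the solution of (1.1) is not rank one if $c>20$, and is inconsistent if $c\ge150^4$. They also showed, for $c>1$, that thresholding the leading eigenvector of $\hat\Sigma$ recovers the support once $\beta>\sqrt c$. They conjectured that no efficient algorithm succeeds for weaker signals when $k=n^{1/2+\varepsilon}$.

Later work supports this conjecture through reductions from planted clique [4, 5] and bounds for low-degree polynomials [13]. Sum-of-squares lower bounds were proved at degree four [25], and at degree $n^{\delta}$ when the signal is polynomially below the spectral threshold [19, 28]. This leaves two questions. At exactly which signal strength does the SDP begin to work? Can a different SDP, in the hierarchy or outside it, work at a lower one? We answer both.

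### 1.1. Our results

The critical quantity is the upper edge of the noise spectrum,

$$\Lambda=\bigl(1+\sqrt{p/n}\bigr)^2 .$$

Throughout, $n,p\to\infty$, $\beta$ may depend on $n$, and "with high probability" means with probability tending to one. We use three assumptions.

- (a) $p/n\to c\in(0,\infty]$ and $k\log p/p\to0$.
- (b) $k\ge p^{3/2+\varepsilon}/n$ for some fixed $\varepsilon>0$.
- (c) $\mathcal C$ is a relaxation of size at most $\exp(p^{\varepsilon/25})$.

For finite $c$, assumptions (a) and (b) amount to $n^{1/2+\varepsilon}\lesssim k\ll n/\log p$. Constant factors in (b) play no role in the proofs.

Fix any sequence $\zeta=\zeta(n)\to0$, possibly zero. A *solution* of $\mathcal C$ is any $X\in\mathcal C$ with $\langle\hat\Sigma,X\rangle\ge(1-\zeta)\operatorname{val}(\mathcal C)$.

**Theorem 1.2 (Strong signal).** *Assume (a), and that $1+\beta\ge(1+\kappa)\Lambda$ for a fixed $\kappa>0$. With high probability:*

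1. *Program (1.1) has a unique optimum, and it has rank one.*
2. *Program (1.2) with $\tau=\frac{\kappa}{2+2\kappa}\cdot\frac{1+\beta}{k}$ has a unique optimum $\hat z\hat z^T$, where $\hat z$ has the same support and signs as $z$.*
3. *Every solution of an $\ell_1$-bounded relaxation has overlap $1-o(1)$.*

Below the same point, no relaxation of moderate size is consistent.

**Theorem 1.3 (Weak signal).** *Assume (a)–(c), and that $1+\beta\le\alpha\Lambda$ for a fixed $\alpha\in(0,1)$. With high probability, every solution $X$ of $\mathcal C$ has the following properties.*

1. *If $\mathcal C$ is $\ell_1$-bounded, then $z^TXz=o(1)$ and $X$ does not have rank one.*
2. *For every $\mathcal C$, $z^TXz\le4\alpha/(1+\alpha)^2+o(1)$, which is bounded away from one.*
3. *For every $\mathcal C$, if $c<\infty$ and $\beta\le\sqrt{p/n}$, then $z^TXz=o(1)$.*

For finite $c$ the threshold is therefore

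$$\beta_{\rm SDP}=c+2\sqrt c,\qquad\text{whereas}\qquad\beta_{\rm PCA}=\sqrt c .$$

This locates the rank-one transition of (1.1) exactly. It also shows that no relaxation satisfying (c) has a better consistency threshold than (1.1). When $p=n$, thresholded PCA needs $\beta>1$, and every such relaxation needs $\beta\ge3$.

The gap widens with the dimension. Let $p=n^{a_0}$ with $1<a_0<2$, and let $k$ satisfy (b) and $k\le p^{1-\varepsilon}$. By part 2 of Theorem 1.3, every relaxation satisfying (c) has vanishing overlap when $\beta=o(p/n)$. A thresholded singular value decomposition estimates $z$ once $\beta\gg\sqrt{p/n}+k\log p/n$ [14], which is smaller by a power of $n$.

Theorem 1.3 rests on the next result, which determines the optimal value.

**Theorem 1.4 (SDP value).** *Assume (a)–(c), and let $\beta\ge0$. There is a matrix $X_0\in\mathcal C$, depending only on $\mathcal C$ and the noise $\Xi$, such that with high probability*

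$$\langle\hat\Sigma,X_0\rangle\ge(1-o(1))\Lambda .$$

*If $\mathcal C$ is $\ell_1$-bounded, then with high probability*

$$\operatorname{val}(\mathcal C)=(1+o(1))\max\{1+\beta,\Lambda\}.$$

This formula explains why PCA does better. Its top eigenvalue leaves the noise spectrum at $\beta=\sqrt c$ with the help of a dense cross term between signal and noise. The $\ell_1$ constraint removes that term, leaving only $1+\beta$. No small SDP can remove the competing value $\Lambda$.

**Corollary 1.5.** *In the setting of Theorem 1.3, let $\mathcal C$ be $\ell_1$-bounded and let $z$ be uniform in $\mathcal W_k$. There is a feasible matrix that is $(1-o(1))$-optimal with high probability, such that every unit vector $\hat z$ computed from it satisfies $\mathbb E\langle\hat z,z\rangle^2=1/p$.*

*Proof.* By Theorem 1.4, $X_0$ is $(1-o(1))$-optimal. It is independent of $z$, and $\mathbb Ezz^T=I/p$. ∎

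Our lower bound builds on several earlier ideas.

- Hiding a structured vector near the top of the spectrum is due to Bandeira, Kunisky and Wein [3]. The random-subspace formulation also underlies the sum-of-squares bounds of [17]; see also [12].
- D'Orsi et al. [14] observed that for $p\gg n$ spectral methods can beat certificate-based ones. They analyzed (1.1) and gave low-degree evidence that such a gap is inherent. Theorem 1.3 proves a gap for all small relaxations, with the exact constant, already when $p$ is proportional to $n$.
- Size lower bounds for general SDPs begin with Lee, Raghavendra and Steurer [24], who used matrix entropy to obtain low-degree squares. Hopkins et al. [19] used robustness to resampling for a related purpose.
- Size bounds for random constraint satisfaction problems appear in [6] for linear programs, and in [22, 30] for semidefinite programs. We claim no priority for the principle that a planted distribution yields such a bound. Proposition 2.2 is the Gaussian statement we need, and we prove it in full.

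Sufficient conditions for (1.1) to have a rank-one optimum, for other classes of inputs, appear in [9]. The scale $p^{3/2}/n$ in (b) agrees with the scale below which [11] constructs sum-of-squares certificates for sparse singular values.

Two limitations should be stated. First, we do not prove the conjecture of [23] for arbitrary polynomial-time algorithms. Part 3 of Theorem 1.3 is its analogue for relaxations in which the data enter through the objective $\langle\hat\Sigma,X\rangle$. Second, our negative results concern the solution matrix and rounding from approximate solutions. As in [23], we do not exclude that an exact optimum carries information about $z$ in a vanishing fraction of its trace.

*Organization.* Section 2 collects the tools. Theorems 1.2, 1.3 and 1.4 are proved in Sections 3, 4 and 5. Section 6 contains two proofs deferred from Section 2.

## 2. Preliminaries

We use two standard Gaussian estimates [8]. Let $G$ be a $d\times p$ matrix of independent standard Gaussians.

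- If $d\le p$, its singular values lie in $[\sqrt p-\sqrt d-O_P(1),\ \sqrt p+\sqrt d+O_P(1)]$.
- For any set $T$ of unit vectors, $\sup_{x\in T}\|Gx\|\le\sqrt d+\mathbb E\sup_{x\in T}\langle g,x\rangle+O_P(1)$, where $g\sim N(0,I_p)$.

Let $P=I-zz^T$, and put

$$a=z^T\hat\Sigma z,\qquad v=P\hat\Sigma z,\qquad b=\|P\hat\Sigma P\| .$$

Then $\hat\Sigma=azz^T+zv^T+vz^T+P\hat\Sigma P$, and $\lambda_2(\hat\Sigma)\le b$ by interlacing.

**Lemma 2.1.** *Assume (a). With high probability, $a=(1+o(1))(1+\beta)$ and $b\le(1+o(1))\Lambda$. Moreover, every trace-one PSD matrix $X$ with overlap $q$ satisfies*

$$\langle\hat\Sigma,X\rangle^{1/2}\le\sqrt{aq}+\sqrt{b(1-q)},\tag{2.1}$$

*and, if $\|X\|_S\le k$,*

$$\langle\hat\Sigma,X\rangle\le(1+\beta)q+\Lambda(1-q)+o(1+\beta+\Lambda).\tag{2.2}$$

*Proof.* We have $a\sim(1+\beta)\chi^2_n/n$ and $\mathcal XP=\Xi P$, which give the estimates on $a$ and $b$. For (2.1), apply the triangle inequality to $\|\hat\Sigma^{1/2}(zz^T+P)X^{1/2}\|_F$.

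The matrix $\Xi P$ is independent of $\mathcal Xz$. Given $\mathcal Xz$, therefore,

$$v\sim N\bigl(0,(a/n)P\bigr).\tag{2.3}$$

Hence $\|v\|_\infty\le\sqrt{4a\log p/n}$ with high probability. If $\|X\|_S\le k$, then

$$|v^TXz|\le\|v\|_\infty\|X\|_S\|z\|_\infty\le\sqrt{4ak\log p/n}=o(\sqrt{a\Lambda}),$$

because $k\log p=o(p)$ and $p/n\le\Lambda$. Now (2.2) follows from $\langle\hat\Sigma,X\rangle\le aq+b(1-q)+2v^TXz$. ∎

Next consider functions of a standard Gaussian vector in $\mathbb R^N$. For a matrix-valued function, $\|\cdot\|_q$ is the $L^q$ norm of its Frobenius norm. The Ornstein–Uhlenbeck semigroup is

$$T_tf(x)=\mathbb E f\bigl(e^{-t}x+\sqrt{1-e^{-2t}}\,x'\bigr),\qquad x'\sim N(0,I_N).$$

It multiplies the Hermite component of degree $j$ by $e^{-tj}$. This also defines $T_\omega f$ for polynomials $f$ and complex $\omega$. We use the following facts.

- (F1) $\|T_1f\|_4\le\|f\|_2$. If $f$ has degree at most $j$ and $q\ge2$, then $\|f\|_q\le(q-1)^{j/2}\|f\|_2$ [20, Chapter 5].
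- (F2) $\|T_\omega f\|_4\le\|f\|_4$ whenever $|\operatorname{Im}\omega|\le\operatorname{Re}\omega$ [29, Chapter III], [15].

The first proposition says that a little noise brings any PSD-valued function close to a low-degree polynomial that is PSD *at every point*. The degree is polylogarithmic in the matrix size and the inverse accuracy, and does not depend on $N$.

**Proposition 2.2.** *Let $A:\mathbb R^N\to\mathcal S_+^r$ be measurable with $\mathbb E(\operatorname{tr}A)^3\le1$, and let $t,\eta\in(0,1/2)$. There is a polynomial map $Q:\mathbb R^N\to\mathcal S_+^r$ of degree at most $Ct^{-2}\log^5(r/\eta)$ such that $\|T_tA-Q\|_2\le\eta$. Here $C$ is an absolute constant.*

The second concerns a random subspace containing a sparse vector. Let $d\le p$ and $\rho=k/p$. Let $y\in\mathbb R^p$ have independent entries, equal to $0$ with probability $1-\rho$ and to each of $\pm\rho^{-1/2}$ with probability $\rho/2$. Independently, let $\theta$ be a uniform unit vector in $\mathbb R^d$ and $G'$ a $d\times p$ standard Gaussian matrix. Write $\mathbb E_*$ for expectation when

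$$G=\theta y^T+(I-\theta\theta^T)G',\tag{2.4}$$

and $\mathbb E$ for expectation when $G$ is standard Gaussian.

**Proposition 2.3.** *If $D\ge1$ and $10^4D^3\le kd/p^{3/2}$, then every nonnegative polynomial $f$ of degree at most $D$ satisfies $\mathbb E_*f(G)\le9\,\mathbb Ef(G)$.*

## 3. Proof of Theorem 1.2 (Strong signal)

Since $zz^T\in\mathcal C$, every solution has value at least $(1-o(1))(1+\beta)$. Together with (2.2), this gives $(1+\beta-\Lambda)(1-q)=o(1+\beta)$, which proves part 3.

For the other parts we use a deterministic lemma. It shows that a rank-one dual certificate suffices once the penalized value exceeds the second eigenvalue.

**Lemma 3.1.** *Let $\tau\ge0$.*

1. *Let $x$ be a unit vector, and let $\sigma\in[-1,1]^p$ satisfy $\sigma^Tx=\|x\|_1$. If $(\hat\Sigma-\tau\sigma\sigma^T)x=\lambda x$ with $\lambda>\lambda_2(\hat\Sigma)$, then $xx^T$ is the unique optimum of (1.2).*
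2. *Such a pair $(x,\sigma)$ exists whenever $a-\tau k>\lambda_2(\hat\Sigma)$.*

*Proof.* Subtracting a PSD matrix cannot raise the second eigenvalue. So $\lambda$ is the largest eigenvalue of $\hat\Sigma-\tau\sigma\sigma^T$, and it is simple. Every feasible $X$ satisfies

$$\langle\hat\Sigma,X\rangle-\tau\|X\|_S\le\langle\hat\Sigma-\tau\sigma\sigma^T,X\rangle\le\lambda .$$

Both inequalities are tight at $xx^T$, and the second is tight only there.

For part 2, let $x$ maximize $x^T\hat\Sigma x-\tau\|x\|_1^2$ on the unit sphere. The maximum $\lambda$ is at least $a-\tau k$. By homogeneity,

$$w^T(\hat\Sigma-\lambda I)w\le\tau\|w\|_1^2\qquad\text{for all }w\in\mathbb R^p,$$

with equality at $x$. The gradient of the left side at $x$ is thus a subgradient of the convex right side. This means $(\hat\Sigma-\lambda I)x=\tau\|x\|_1\sigma$ for some $\sigma$ as in part 1. ∎

Let $\tau_1$ be the penalty in the theorem. By Lemma 2.1, with high probability

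$$a-\tau_1k-b\ge\Bigl(\frac{\kappa}{2+2\kappa}-o(1)\Bigr)(1+\beta)>0.\tag{3.1}$$

Thus for every $\tau\in[0,\tau_1]$, program (1.2) has a unique optimum $X(\tau)$, and it has rank one.

We identify $X(\tau_1)$ by a primal–dual construction, as in [1]. Let $S$ be the support of $z$, and view $\mathbb R^S$ as a subspace of $\mathbb R^p$. Let $x\in\mathbb R^S$ be the leading unit eigenvector of $\hat\Sigma_{SS}-\tau_1kzz^T$. Its eigenvalue satisfies $\lambda\ge a-\tau_1k>b$, so it is simple.

Write $x=\gamma z+e$ with $\gamma\ge0$ and $e\perp z$. Projecting the eigenvector equation onto $z^\perp$ gives

$$\lambda e=\gamma v_S+(P\hat\Sigma P)_{SS}\,e,\qquad\text{so}\qquad\|e\|\le\frac{\|v_S\|}{\lambda-b}.$$

By (2.3), (3.1) and $1+\beta\ge p/n$, we obtain $\|e\|^2=O_P(k/p)$. In particular $\gamma\to1$.

The law of $e$ is invariant under orthogonal maps of $\mathbb R^S$ that fix $z$. Hence

$$\|e\|_\infty=O_P\bigl(\|e\|\sqrt{\log p/k}\bigr)=O_P\bigl(\sqrt{\log p/p}\bigr)=o_P(k^{-1/2}).$$

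So $x$ has the same support and signs as $z$, and $\|x\|_1=\gamma\sqrt k$.

Set $\sigma_i=\sqrt k\,z_i$ for $i\in S$, and $\sigma_i=(\hat\Sigma x)_i/(\tau_1\|x\|_1)$ for $i\notin S$. Then $(\hat\Sigma-\tau_1\sigma\sigma^T)x=\lambda x$. Condition on the columns of $\mathcal X$ in $S$, which determine $x$. For $i\notin S$, the entry $(\hat\Sigma x)_i$ is then centered Gaussian with variance $x^T\hat\Sigma x/n$. By (2.1), this is at most $(a+b)/n$. Therefore

$$\max_{i\notin S}|\sigma_i|=O_P\left(\sqrt{\frac{k\log p}{n(1+\beta)}}\right)=o_P(1).$$

Lemma 3.1 gives $X(\tau_1)=xx^T$, which proves part 2.

Finally, $X(\tau)$ is continuous in $\tau$, by uniqueness and compactness, and $\|X(\tau_1)\|_S\le k$. So for some $\tau\in[0,\tau_1]$ we have $\|X(\tau)\|_S\le k$ and $\tau(\|X(\tau)\|_S-k)=0$. Any other matrix $X$ feasible for (1.1) satisfies

$$\langle\hat\Sigma,X\rangle\le\langle\hat\Sigma,X\rangle-\tau\|X\|_S+\tau k<\langle\hat\Sigma,X(\tau)\rangle-\tau\|X(\tau)\|_S+\tau k=\langle\hat\Sigma,X(\tau)\rangle .$$

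This proves part 1. ∎

## 4. Proof of Theorem 1.3 (Weak signal)

We use Theorem 1.4, which is proved in the next section. With high probability, every solution $X$ satisfies

$$\langle\hat\Sigma,X\rangle\ge(1-o(1))\Lambda.\tag{4.1}$$

Let $q=z^TXz$.

*Part 1.* Combining (2.2) with (4.1) gives $(1-\alpha)\Lambda q\le o(\Lambda)$, so $q=o(1)$. Suppose that $X=xx^T$. Then $\|x\|_1\le\sqrt k$, and the second Gaussian estimate of Section 2 gives

$$\langle\hat\Sigma,X\rangle^{1/2}\le\frac{\sqrt{\beta q}\,\|u\|+\|\Xi x\|}{\sqrt n}\le o(\sqrt\Lambda)+1+\sqrt{\frac{2k\log(2p)}{n}}=1+o(\sqrt\Lambda).$$

Since $\Lambda$ is bounded away from one, this contradicts (4.1).

*Part 2.* By (2.1) and (4.1),

$$\sqrt{\alpha q}+\sqrt{1-q}\ge1-o(1).$$

The left side is strictly concave in $q$. It equals one at $q=0$ and at $q=4\alpha/(1+\alpha)^2$. The claimed bound follows.

*Part 3.* Fix $s>0$ and put $\beta'=\sqrt c+s$. Let

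$$W=P+\sqrt{\frac{1+\beta'}{1+\beta}}\,zz^T .$$

Then $W\hat\Sigma W$ is distributed as the sample covariance matrix of model (1.3) with signal strength $\beta'$. By [2], its largest eigenvalue converges in probability to

$$(1+\beta')(1+c/\beta')=(1+\sqrt c)^2+s^2/\beta' .$$

Hence $\hat\Sigma\preceq(\Lambda+s^2/\beta'+o(1))W^{-2}$, and

$$\langle\hat\Sigma,X\rangle\le\Bigl(\Lambda+\frac{s^2}{\beta'}+o(1)\Bigr)\Bigl(1-\frac{\beta'-\beta}{1+\beta'}\,q\Bigr).$$

Since $\beta'-\beta\ge s-o(1)$, comparison with (4.1) gives $q\le s(1+\beta')/\beta'+o(1)$. Letting $s\to0$ completes the proof. ∎

**Remark 4.1.** No choice of penalty, even a data-dependent one, makes (1.2) consistent in this range. Apply Theorem 1.4 to (1.1) with sparsity $\lfloor k/2\rfloor$, so that $\|X_0\|_S\le k/2$. An optimum $X$ of (1.2) with overlap above $1/2$ has $\|X\|_S>k/2$. It therefore satisfies $\langle\hat\Sigma,X\rangle\ge\langle\hat\Sigma,X_0\rangle$, and the proof of part 2 applies to it.

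## 5. Proof of Theorem 1.4 (SDP value)

Write $h(Y)=\sup_{X\in\mathcal C}\langle Y,X\rangle$. This function is monotone in the PSD order. The main step shows that $\mathcal C$ contains a matrix lying almost entirely in a random subspace of small relative dimension.

**Lemma 5.1.** *Assume (c). Let $d\le p$ satisfy $kd/p^{3/2}\ge c_1p^\varepsilon$ for a fixed $c_1>0$, and let $G$ be a $d\times p$ standard Gaussian matrix. Then $h(G^TG/p)\ge1-o(1)$ with high probability.*

The idea is to smooth the dual certificates of the SDP and replace them by a polynomial, using Proposition 2.2. By Proposition 2.3, the polynomial certificate remains valid under the planted law (2.4). Under that law a sparse vector of value almost one exists.

*Proof.* Given $y$ as in (2.4), let $K$ be its number of nonzero entries. Choose $w=w(y)\in\mathcal W_k$ that agrees in sign with $y$ on $\min\{K,k\}$ of them. Since $K/k\to1$ in probability, under the planted law

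$$\|Gw\|\ge\theta^TGw=\langle y,w\rangle=\sqrt p\,\frac{\min\{K,k\}}{k}=(1-o_P(1))\sqrt p.\tag{5.1}$$

*Normalization.* For each $w\in\mathcal W_k$, fix $B_w\in\mathcal L\cap\mathcal S_+^r$ with $\pi(B_w)=ww^T$. Let $\bar B=\mathbb E_*B_w$. Every $w$ has positive probability, so the range of $\bar B$ contains the range of every $B_w$.

Restrict $\mathcal L$ to matrices whose range lies in that of $\bar B$. This keeps all the $B_w$ and can only decrease $h$. After a change of basis, which does not increase $r$, we may assume $\bar B=I_r$. In particular, $I_r\in\mathcal L$ and $\mathbb E_*\operatorname{tr}B_w=r$.

*Certificates.* Let $Y=G^TG/p$ and $f(G)=h(Y)$. The program defining $h(Y)$ is bounded and strictly feasible. By SDP duality, there is $A(G)\in\mathcal S_+^r$ such that

$$\langle A(G),M\rangle=f(G)-\langle Y,\pi(M)\rangle\qquad\text{for all }M\in\mathcal L.\tag{5.2}$$

We take the one of least Frobenius norm, which is a measurable function of $G$. Setting $M=I_r$ gives $\operatorname{tr}A(G)\le\|Y\|$. So $\mathbb E(\operatorname{tr}A)^3$ is bounded by an absolute constant.

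The function $\sqrt f=\sup_{X\in\mathcal C}\|GX^{1/2}\|_F/\sqrt p$ is $p^{-1/2}$-Lipschitz. The Gaussian Poincaré inequality then gives

$$\operatorname{Var}f\le4\,\mathbb Ef/p=O(1/p).\tag{5.3}$$

It therefore suffices to show that $\mathbb Ef\ge1-o(1)$.

*Polynomial certificates.* Apply Proposition 2.2 to a constant multiple of $A$, with $t=1/\log p$ and $\eta=1/(rp)$. We obtain a polynomial $Q$, PSD at every point, with $\|T_tA-Q\|_2=O(\eta)$. Its degree is at most some $D_0\ge2$ with $D_0=O(p^{\varepsilon/5}\log^2p)$.

Let $\Pi$ be the orthogonal projection onto polynomials of degree at most $D_0$, and put

$$\bar f=\Pi T_tf,\qquad R=\Pi T_tA-Q=\Pi(T_tA-Q).$$

Then $\mathbb E(\bar f-\mathbb Ef)^2=O(1/p)$ and $\mathbb E\|R\|_F^2=O(\eta^2)$.

Fix $w$, set $M=B_w$ in (5.2), and apply $\Pi T_t$ to both sides. This yields

$$\langle Q(G)+R(G),B_w\rangle=\bar f(G)-e^{-2t}\frac{\|Gw\|^2}{p}-(1-e^{-2t})\frac dp .$$

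Both sides are polynomials, so the identity holds at every $G$. Since $Q(G)$ and $B_w$ are PSD,

$$e^{-2t}\frac{\|Gw\|^2}{p}\le\bar f(G)+\|R(G)\|_F\operatorname{tr}B_w\qquad\text{for all }G\text{ and all }w\in\mathcal W_k.\tag{5.4}$$

*Passing to the planted law.* We have $D_0^3=o(p^\varepsilon)$, so Proposition 2.3 applies at degree $2D_0$. Applied to $(\bar f-\mathbb Ef)^2$ and to $\|R\|_F^2$, it shows that under the planted law

$$\bar f(G)=\mathbb Ef+o_P(1),\qquad\|R(G)\|_F=O_P(\eta).$$

Markov's inequality gives $\operatorname{tr}B_w=O_P(r)$, and $\eta r=1/p$. So the right side of (5.4) is $\mathbb Ef+o_P(1)$. By (5.1), the left side is at least $1-o_P(1)$. Hence $\mathbb Ef\ge1-o(1)$. ∎

We now prove the theorem. Let $\hat\Sigma_0=\Xi^T\Xi/n$. Fix $\delta\in(0,1)$ and let $d=\min\{n,\lfloor\delta p\rfloor\}$. The ratio $d/n$ is bounded below, so by (b) Lemma 5.1 applies.

Let $V$ be the span of the top $d$ eigenvectors of $\hat\Sigma_0$, with orthogonal projection $P_V$. This subspace is uniformly distributed, as is the row space $V'$ of $G$. Since $G^TG\preceq\|G\|^2P_{V'}$, Lemma 5.1 gives, with high probability,

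$$h(P_V)\ge(1+\sqrt\delta)^{-2}-o(1).$$

Also $\hat\Sigma_0\succeq\lambda_d(\hat\Sigma_0)P_V$, and with high probability

$$\lambda_d(\hat\Sigma_0)\ge(1-\psi(\delta)-o(1))\Lambda,\qquad\text{where }\psi(\delta)\to0\text{ as }\delta\to0 .$$

For $c<\infty$, this follows from the Marchenko–Pastur law, whose support ends at $(1+\sqrt c)^2$. For $c=\infty$, we have $d=n$ eventually, and it follows from the bound on the smallest singular value. Since $\delta$ is arbitrary, $h(\hat\Sigma_0)\ge(1-o(1))\Lambda$.

Choose $X_0\in\mathcal C$, as a measurable function of $\Xi$, with $\langle\hat\Sigma_0,X_0\rangle\ge h(\hat\Sigma_0)-1/n$. Let $\hat u=u/\|u\|$. Projecting the data matrix away from $\hat u$ removes the signal, so

$$\langle\hat\Sigma,X_0\rangle\ge\frac1n\bigl\|(I-\hat u\hat u^T)\Xi X_0^{1/2}\bigr\|_F^2=\langle\hat\Sigma_0,X_0\rangle-\frac1n\bigl\|\hat u^T\Xi X_0^{1/2}\bigr\|^2 .$$

Given $\Xi$, the subtracted term has mean $\langle\hat\Sigma_0,X_0\rangle/n$. This proves the first assertion.

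For the second, $zz^T\in\mathcal C$ gives $\operatorname{val}(\mathcal C)\ge(1-o(1))(1+\beta)$. The matching upper bound is (2.2). ∎

## 6. Deferred proofs from Section 2 (preliminaries)

Proposition 2.2 needs two lemmas. The first shows that at some noise level, the square root of a PSD-valued function keeps half of its mass under further noise.

**Lemma 6.1.** *Let $A:\mathbb R^N\to\mathcal S_+^r$ satisfy $\mathbb E(\operatorname{tr}A)^3\le1$ and $\mu=\mathbb E\operatorname{tr}A>0$. Let $s>0$, and let $M\ge1$ be an integer with $M\ge2\log(r/\mu^2)$. For some $i\in\{0,\dots,M-1\}$, the function $F=(T_{is}A)^{1/2}$ satisfies $\|T_sF\|_2^2\ge\mu/2$.*

*Proof.* Let $\Phi(A)=\mathbb E\operatorname{tr}(A\log A)$. No eigenvalue exceeds the trace. Jensen's inequality for the measure with density $\operatorname{tr}A/\mu$ therefore gives

$$\Phi(A)\le\mathbb E[\operatorname{tr}A\,\log\operatorname{tr}A]\le\mu\log\frac{\mathbb E(\operatorname{tr}A)^2}{\mu}\le\mu\log\frac1\mu .$$

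Jensen's inequality for a uniformly chosen eigenvalue gives $\Phi(T_{Ms}A)\ge\mu\log(\mu/r)$. The total decrease over $M$ steps is thus at most $M\mu/2$. So for some $i<M$, the function $A'=T_{is}A$ satisfies

$$\Phi(A')-\Phi(T_sA')\le\mu/2 .$$

Let $x,x'$ be standard Gaussian vectors with correlation $e^{-s}$. Put $U=A'(x')$ and $V=\mathbb E[U\mid x]=T_sA'(x)$. Almost surely $\ker V\subseteq\ker U$, so $\operatorname{tr}(U\log V)$ is well defined.

For scalars,

$$(\sqrt\lambda-\sqrt{\lambda'})^2\le\lambda\log(\lambda/\lambda')-\lambda+\lambda' .$$

Apply this to each pair of eigenvalues of $U$ and $V$, weight by the squared inner product of the eigenvectors, and sum. The result is

$$\|U^{1/2}-V^{1/2}\|_F^2\le\operatorname{tr}(U\log U-U\log V-U+V).$$

Conditioning on $x$ shows that the right side has mean $\Phi(A')-\Phi(T_sA')$. Among functions of $x$, the best $L^2$ predictor of $F(x')=U^{1/2}$ is $T_sF(x)$. Therefore

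$$\mu-\|T_sF\|_2^2=\mathbb E\|F(x')-T_sF(x)\|_F^2\le\mathbb E\|U^{1/2}-V^{1/2}\|_F^2\le\mu/2 .\qquad∎$$

The second lemma is a dual form of the heat-smoothing estimates for tail spaces in [16, 18]. We include a short proof.

**Lemma 6.2.** *Let $f$ be real-valued with $\|f\|_4\le1$, let $0<s\le1$, and let $D\ge1$ be an integer. Some polynomial $g$ of degree at most $D$ satisfies $\|T_sf-g\|_4\le e^{-Ds^2/4}$.*

*Proof.* Polynomials are dense in $L^4$, so we may assume that $f$ is one. By duality, the distance to be bounded equals $\mathbb E[\chi\,T_sf]$, for some $\chi$ with $\|\chi\|_{4/3}\le1$ that annihilates all polynomials of degree at most $D$.

Consider the entire function $\varphi(\omega)=\mathbb E[\chi\,T_\omega f]$ on the triangle $|\operatorname{Im}\omega|\le\operatorname{Re}\omega\le2$. On the two slanted sides, $|\varphi|\le1$ by (F2), and $\operatorname{Re}\omega^2=0$. On the vertical side, $\operatorname{Re}\omega^2\le4$. There, with $f_{>D}$ the part of $f$ of Hermite degree above $D$, (F1) gives

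$$|\varphi(\omega)|\le\|T_\omega f_{>D}\|_4\le\|T_{\omega-1}f_{>D}\|_2\le e^{-D}.$$

So $|\varphi(\omega)e^{D\omega^2/4}|\le1$ on the boundary. The maximum principle at $\omega=s$ completes the proof. ∎

**Proof of Proposition 2.2.** Set

$$\mu_*=(\eta/2)^4,\qquad J=\lceil\log_2(1/\mu_*)\rceil,\qquad M=\lceil2\log(r/\mu_*^2)\rceil,\qquad s=\frac{t}{JM}.$$

Start from $A_0=A$. While $\mathbb E\operatorname{tr}A_j>\mu_*$, take $i_j$ and $F_j$ from Lemma 6.1 applied to $A_j$, and define

$$A_{j+1}=T_s(F_j^2)-(T_sF_j)^2=T_{(i_j+1)s}A_j-(T_sF_j)^2 .$$

This is a conditional variance of a symmetric matrix, so it is PSD. Its trace is at most $T_{(i_j+1)s}\operatorname{tr}A_j$, so $\mathbb E(\operatorname{tr}A_{j+1})^3\le1$. By Lemma 6.1, $\mathbb E\operatorname{tr}A_{j+1}\le\frac12\mathbb E\operatorname{tr}A_j$.

The process therefore stops after $J'\le J$ steps, having used total time at most $JMs=t$. Consequently,

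$$T_tA=\sum_{j<J'}T_{t_j}\bigl[(T_sF_j)^2\bigr]+T_{t'}A_{J'}\tag{6.1}$$

for some $t_j,t'\ge0$. By Cauchy–Schwarz,

$$\|A_{J'}\|_2^2\le\mathbb E(\operatorname{tr}A_{J'})^2\le\bigl(\mathbb E\operatorname{tr}A_{J'}\cdot\mathbb E(\operatorname{tr}A_{J'})^3\bigr)^{1/2}\le(\eta/2)^2 .$$

Next, $\|F_j\|_4^4=\mathbb E(\operatorname{tr}F_j^2)^2\le1$. Put $\eta'=\eta/(6rJ)$ and $D=\lceil4s^{-2}\log(1/\eta')\rceil$. Applying Lemma 6.2 entrywise gives a symmetric matrix polynomial $S_j$ of degree at most $D$ with $\|T_sF_j-S_j\|_4\le r\eta'$. By Hölder's inequality,

$$\|(T_sF_j)^2-S_j^2\|_2\le r\eta'(2+r\eta')\le\frac{\eta}{2J}.$$

Let $Q=\sum_{j<J'}T_{t_j}(S_j^2)$. It is PSD at every point, and $\|T_tA-Q\|_2\le\eta$ by (6.1). Its degree is at most $2D=O(t^{-2}\log^5(r/\eta))$. ∎

**Proof of Proposition 2.3.** The Hermite computation follows Mao and Wein [26]. Let $H_\nu$ be the orthonormal Hermite polynomials, and put

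$$L_j=\sum_{|\nu|=j}(\mathbb E_*H_\nu)H_\nu,\qquad L=\sum_{j=0}^DL_j .$$

Then $\mathbb E_*f=\mathbb E[Lf]$ for every $f$ of degree at most $D$.

Let $m_\ell=\mathbb E_*H_\ell(y_1)$. For one column $g$ of (2.4) and a multi-index with $|\nu|=\ell$, the Hermite generating function gives

$$\mathbb E_*[H_\nu(g)\mid\theta]=m_\ell\sqrt{\ell!/\nu!}\;\theta^\nu .$$

The columns are independent given $\theta$. With $\theta'$ an independent copy of $\theta$, the multinomial theorem yields

$$\|L_j\|_2^2=\mathbb E\langle\theta,\theta'\rangle^j\sum_{\ell_1+\dots+\ell_p=j}\ \prod_{i=1}^pm_{\ell_i}^2.\tag{6.2}$$

The first factor lies between $0$ and $(j/d)^{j/2}$.

The variable $y_1$ is symmetric with unit variance, so $m_0=1$ and $m_1=m_2=m_3=0$. For $\ell\ge4$, use $\sqrt{\ell!}\,H_\ell(y)=\mathbb E(y+\mathrm iZ)^\ell$ with $Z\sim N(0,1)$. This gives

$$\sqrt{\ell!}\,|m_\ell|\le2^{\ell/2-1}\bigl(\rho^{1-\ell/2}+\ell^{\ell/2}\bigr)\le(2\ell)^{\ell/2}\rho^{1-\ell/2}.$$

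Since $\ell!\ge(\ell/e)^\ell$, we get $m_\ell^2\le\rho^2(6/\rho)^\ell$.

The hypothesis and $d\le p$ imply $p\rho^2\ge1$. For $x=\frac\rho{12}(p\rho^2)^{-1/4}$, we then have $\sum_{\ell\ge4}m_\ell^2x^\ell\le1/(8p)$. The sum in (6.2) is therefore at most $x^{-j}(1+1/(8p))^p\le2x^{-j}$. As $x^{-2}=144p^{3/2}/k$,

$$\|L_j\|_2^2\le2\Bigl(\frac{144\,j\,p^{3/2}}{kd}\Bigr)^{j/2}.$$

Take $q=2D$. For $1\le j\le D$, (F1) and the hypothesis give

$$\|L_j\|_q\le\sqrt2\Bigl(\frac{576\,D^3p^{3/2}}{kd}\Bigr)^{j/4}\le\sqrt2\cdot2^{-j}.$$

Thus $\|L\|_q\le1+\sqrt2<3$.

Finally, let $f\ge0$ have degree at most $D$. From $\|f\|_2\le\|f\|_1^{1/3}\|f\|_4^{2/3}$ and (F1), we get $\|f\|_2\le3^D\|f\|_1$. With $q'$ the exponent conjugate to $q$,

$$\mathbb E_*f\le\|L\|_q\|f\|_{q'}\le3\,\|f\|_1^{1-1/D}\|f\|_2^{1/D}\le9\|f\|_1=9\,\mathbb Ef .\qquad∎$$

## References

1. Amini, A. A. and Wainwright, M. J. (2009). High-dimensional analysis of semidefinite relaxations for sparse principal components. *Ann. Statist.* **37** 2877–2921.
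2. Baik, J. and Silverstein, J. W. (2006). Eigenvalues of large sample covariance matrices of spiked population models. *J. Multivariate Anal.* **97** 1382–1408.
3. Bandeira, A. S., Kunisky, D. and Wein, A. S. (2020). Computational hardness of certifying bounds on constrained PCA problems. In *ITCS*.
4. Berthet, Q. and Rigollet, P. (2013). Complexity theoretic lower bounds for sparse principal component detection. In *COLT*.
5. Brennan, M. and Bresler, G. (2019). Optimal average-case reductions to sparse PCA: From weak assumptions to strong hardness. In *COLT*.
6. Brown-Cohen, J. and Raghavendra, P. (2020). Extended formulation lower bounds for refuting random CSPs. In *SODA*.
7. d'Aspremont, A., El Ghaoui, L., Jordan, M. I. and Lanckriet, G. (2007). A direct formulation for sparse PCA using semidefinite programming. *SIAM Rev.* **49** 434–448.
8. Davidson, K. R. and Szarek, S. J. (2001). Local operator theory, random matrices and Banach spaces. In *Handbook of the Geometry of Banach Spaces* I. North-Holland.
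9. Del Pia, A. and Zhou, D. (2025). A randomized algorithm for sparse PCA based on the basic SDP relaxation. arXiv:2507.09148.
10. Deshpande, Y. and Montanari, A. (2013). Sparse PCA via covariance thresholding. arXiv:1311.5179.
11. Diakonikolas, I., Hopkins, S. B., Pensia, A. and Tiegel, S. (2025). SoS certificates for sparse singular values and their applications. In *STOC*.
12. Diakonikolas, I., Karmalkar, S., Pang, S. and Potechin, A. (2024). Sum-of-squares lower bounds for non-Gaussian component analysis. arXiv:2410.21426.
13. Ding, Y., Kunisky, D., Wein, A. S. and Bandeira, A. S. (2019). Subexponential-time algorithms for sparse PCA. arXiv:1907.11635.
14. d'Orsi, T., Kothari, P. K., Novikov, G. and Steurer, D. (2020). Sparse PCA: Algorithms, adversarial perturbations and certificates. arXiv:2011.06585.
15. Epperson, J. B. (1989). The hypercontractive approach to exactly bounding an operator with complex Gaussian kernel. *J. Funct. Anal.* **87** 1–30.
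16. Eskenazis, A. and Ivanisvili, P. (2019). Polynomial inequalities on the Hamming cube. arXiv:1902.02406.
17. Ghosh, M., Jeronimo, F. G., Jones, C., Potechin, A. and Rajendran, G. (2020). Sum-of-squares lower bounds for Sherrington–Kirkpatrick via planted affine planes. In *FOCS*.
18. Heilman, S., Mossel, E. and Oleszkiewicz, K. (2014). Strong contraction and influences in tail spaces. arXiv:1406.7855.
19. Hopkins, S. B., Kothari, P. K., Potechin, A., Raghavendra, P., Schramm, T. and Steurer, D. (2017). The power of sum-of-squares for detecting hidden structures. In *FOCS*.
20. Janson, S. (1997). *Gaussian Hilbert Spaces*. Cambridge Univ. Press.
21. Johnstone, I. M. and Lu, A. Y. (2009). On consistency and sparsity for principal components analysis in high dimensions. *J. Amer. Statist. Assoc.* **104** 682–693.
22. Kothari, P. K. and Lin, A. D. (2026). Exponential lower bounds on semidefinite programming relaxations for CSPs. arXiv:2612.02300.
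23. Krauthgamer, R., Nadler, B. and Vilenchik, D. (2015). Do semidefinite relaxations solve sparse PCA up to the information limit? *Ann. Statist.* **43** 1300–1322.
24. Lee, J. R., Raghavendra, P. and Steurer, D. (2015). Lower bounds on the size of semidefinite programming relaxations. In *STOC*.
25. Ma, T. and Wigderson, A. (2015). Sum-of-squares lower bounds for sparse PCA. arXiv:1507.06370.
26. Mao, C. and Wein, A. S. (2021). Optimal spectral recovery of a planted vector in a subspace. arXiv:2105.15081.
27. Paul, D. (2007). Asymptotics of sample eigenstructure for a large dimensional spiked covariance model. *Statist. Sinica* **17** 1617–1642.
28. Potechin, A. and Rajendran, G. (2020). Machinery for proving sum-of-squares lower bounds on certification problems. arXiv:2011.04253.
29. Stein, E. M. (1970). *Topics in Harmonic Analysis Related to the Littlewood–Paley Theory*. Princeton Univ. Press.
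30. Exponential lower bounds for linear and semidefinite formulations and their approximations via bounded independence (2026). arXiv:2612.35578.
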